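# Almost polynomial bounds in the inverse theorem for the $U^3$ norm on arbitrary finite abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $1$-bounded function on a finite abelian group $G$ with $\|f\|_{U^3(G)}\ge\eta$. We show that $f$ has local correlation $\eta^{O(1/\varepsilon)}$ with quadratic phases on a Bohr set of rank $O(\varepsilon^{-1}\log^{1+\varepsilon}(1/\eta))$. We also show that $f$ has correlation $\eta^{O(\ell)}$ with a degree two nilsequence, where $\ell=\log(3+\min(m,\log(1/\eta)))$ and $m$ is the exponent of $G$. Along the way we prove Marton's conjecture in $m$-torsion groups with exponent $O(\log m)$. This gives the optimal dependence on $p$ in the inverse theorem for $U^3(\mathbb F_p^n)$.

## 1. Introduction

This paper concerns the bounds that can be achieved in the inverse theorem for $U^3(G)$ when nothing is assumed about the finite abelian group $G$.

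### 1.1. The uniformity norm

Write $e(\theta)=e^{2\pi i\theta}$, and let $\hat G$ be the group of homomorphisms $x\mapsto\xi\cdot x$ from $G$ to $\mathbb R/\mathbb Z$, which we call characters. For $f\colon G\to\mathbb C$ put
$$a_f(h,\xi)=\mathbb E_{x\in G}f(x+h)\overline{f(x)}e(-\xi\cdot x),\qquad \|f\|_{U^3(G)}^8=\mathbb E_{h\in G}\sum_{\xi\in\hat G}|a_f(h,\xi)|^4 .$$
A map from an abelian group to $\mathbb R/\mathbb Z$ is *quadratic* if its third differences vanish. A map on a subset is *locally quadratic* if they vanish wherever they are defined. For a family $S$ of characters, $\mathrm{Bohr}(S,\rho)$ is the set of $x$ with $\|\xi\cdot x\|_{\mathbb R/\mathbb Z}<\rho$ for all $\xi\in S$.

### 1.2. Locally quadratic formulation

Extending work of Green and Tao [9] and Samorodnitsky [15], Jamneshan and Tao [11, Theorem 1.6] proved the estimate (1.1) below for every $G$. Their bounds are $|S|\ll\eta^{-O(1)}$ and $\rho\gg\exp(-\eta^{-O(1)})$, with right-hand side $\eta^{O(1)}$. We keep the correlation polynomial and make the rank almost logarithmic.

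**Theorem 1.1 (Locally quadratic version).** *Let $G$ be a finite abelian group, let $0<\eta\le1/2$, and let $f\colon G\to\mathbb C$ be $1$-bounded with $\|f\|_{U^3(G)}\ge\eta$. Let $0<\varepsilon\le1$ and $M=\varepsilon^{-1}\log^{1+\varepsilon}(1/\eta)$. Then there are $S\subset\hat G$ with $|S|\ll M$ and $\rho_0\ge e^{-O(M)}$ with the following property. For every $0<\rho\le\rho_0$ there are a locally quadratic $\phi\colon\mathrm{Bohr}(S,\rho)\to\mathbb R/\mathbb Z$ and a map $\xi\colon G\to\hat G$ such that*
$$\mathbb E_{x\in G}\big|\mathbb E_{h\in \mathrm{Bohr}(S,\rho)}f(x+h)e(-\phi(h)-\xi(x)\cdot h)\big|\ge\eta^{O(1/\varepsilon)}.\tag{1.1}$$

In particular the Bohr set can be taken regular, by [9, Lemma 8.2].

### 1.3. Nilmanifold formulation

As in [11, Definition 1.9], let $H(\mathbb R^N)$ be the group of pairs $(\theta,\psi)$, where $\theta\in\mathbb R^N$ and $\psi$ is a real polynomial on $\mathbb R^N$ of degree at most two. The group law is
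$$(\theta,\psi)(\theta',\psi')=(\theta+\theta',\psi(\cdot+\theta')+\psi').$$
The lattice $H(\mathbb Z^N)$ consists of the pairs with $\theta\in\mathbb Z^N$ and $\psi(\mathbb Z^N)\subset\mathbb Z$. We use the degree two prefiltration of [11], and the right-invariant metric in which coordinate vectors and monomials are orthonormal.

In [11, Theorem 1.10] the next statement is proved with $N\ll\eta^{-O(1)}$, Lipschitz norm $\exp(\eta^{-O(1)})$ and correlation $\exp(-\eta^{-O(1)})$.

**Theorem 1.2 (Nilmanifold version).** *Let $G,f,\eta$ be as in Theorem 1.1, let $m$ be the exponent of $G$, and put*
$$\ell=\log\big(3+\min(m,\log(1/\eta))\big).$$
*Then there are $N\ll\ell\log(1/\eta)$, a polynomial map $g\colon G\to H(\mathbb R^N)/H(\mathbb Z^N)$, and a $1$-bounded function $F$ with Lipschitz constant $O(N)$, such that*
$$|\mathbb E_{x\in G}f(x)\overline{F(g(x))}|\ge\eta^{O(\ell)}.$$
*If $G$ is generated by $r$ elements, then also $N\ll\log(1/\eta)+r$.*

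In vector spaces one can use a global quadratic phase, and here we find the true order of the exponent.

**Theorem 1.3 (Vector spaces).** *If $G=\mathbb F_p^n$ and $f,\eta$ are as above, there is a quadratic $\phi\colon G\to\mathbb R/\mathbb Z$ with $|\mathbb E_xf(x)e(-\phi(x))|\ge\eta^{O(\log p)}$. The exponent cannot be replaced by $o(\log p)$.*

The closest earlier results known to us are as follows.

* Sanders' Bogolyubov–Ruzsa lemma [16] leads to quasipolynomial bounds, with rank a fixed power of $\log(1/\eta)$. That lemma has recently been refined [4, 10], but as far as we know this route does not reach the power $1+\varepsilon$.
* For $|G|$ odd, Raghavan [14, Theorem 1.8] gives a locally quadratic inverse theorem, with a sketch of proof. Its rank is $M'=\log(1/\eta)(\log\log(1/\eta))^{O(1)}$ and its local correlation is $e^{-O(M')}$. He notes that he does not obtain a single factor of $\log\log(1/\eta)$.
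* Gowers, Green, Manners and Tao [6, 7] obtained polynomial bounds in $\mathbb F_p^n$, from a form of Marton's conjecture with exponent $O(p^3)$.
* For higher norms, Candela, González-Sánchez and Szegedy [2] have proved the qualitative conjecture of [11]. Milićević [13] has quasipolynomial bounds for $U^4(G)$ when $(|G|,6)=1$.

We do not prove Theorem 1.2 with $\ell=O(1)$ for all $G$.

### 1.4. Sets of small doubling

The inverse theorems rest on two results of Freiman type. A *coset progression of rank $d$* is a set
$$P=H+\{n_1x_1+\dots+n_dx_d:|n_i|\le T_i\},$$
with $H$ a finite subgroup and $T_i$ positive integers. It is *proper* if $|P|=|H|\prod(2T_i+1)$.

**Theorem 1.4.** *Let $A$ be a finite non-empty subset of an abelian group with $|A+A|\le K|A|$, where $K\ge3$. Let $0<\varepsilon\le1$ and $M=\varepsilon^{-1}\log^{1+\varepsilon}K$. Then there is a proper coset progression $P$, of rank $O(M/\log 2M)$ and size at least $e^{-O(M)}|A|$, such that every probability measure on $P$ gives mass at least $K^{-O(1/\varepsilon)}$ to some translate of $A$.*

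For $\varepsilon\asymp1/\log\log K$ all losses are $K^{O(\log\log K)}$, as in Raghavan's theorem [14, Theorem 1.4], and the rank improves from $O(\log K\log\log K)$ to $O(\log K)$. Lovett and Regev [12] showed that progressions of rank $O(\log K)$ cannot achieve polynomial losses throughout.

**Theorem 1.5.** *Let $A,K$ be as in Theorem 1.4, and suppose that the ambient group is annihilated by $m\ge2$. Then some coset of a finite subgroup $H$ satisfies*
$$|A\cap(z+H)|\ge K^{-O(\log m)}\max(|A|,|H|).$$
*Moreover, $A$ is covered by $K^{O(\log m)}$ cosets of a subgroup of size at most $|A|$.*

The exponent in [7] is $O(m^3)$. The order $\log m$ is optimal. Indeed, let $q=\lfloor\sqrt p\rfloor$. The set $\{1,\dots,q\}^n\subset\mathbb F_p^n$ has doubling at most $2^n$, and it meets each affine subspace of dimension at most $n/2$ in at most $q^{n/2}$ points.

Both proofs use the penalised minimisation of [6]. Raghavan, with a refinement due to Yip, showed that the iterated *sums* of a minimiser grow slowly [14, Proposition 3.1]. For Theorem 1.4 we prove a dual statement: its iterated *intersections* shrink slowly, so that the minimiser itself has many almost periods. For Theorem 1.5 we first make the minimiser invariant under dilations. This lets us replace the $m\times m$ array of [7] by a $2\times m$ array.

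### 1.5. Notation

All constants implied by $O(\cdot)$, $\ll$ and $\asymp$ are absolute. Random variables take finitely many values. We write $\mathbb H$ for Shannon entropy and $\mathbb I$ for mutual information.

## 2. Entropy arguments

### 2.1. Ensembles

An *ensemble* $\mathbf X=(X|T)$ is a group-valued random variable $X$ together with a random variable $T$, its label. Its *fibres* are the variables $(X|T=t)$, and $\mathbb H(\mathbf X)=\mathbb H(X|T)$. We identify two ensembles if the law of a random fibre has the same distribution in both. An ordinary random variable is an ensemble with constant label. A *refinement* of $(X|T)$ is an ensemble $(X|T,T')$.

We form $\mathbf X\pm\mathbf Y$ from independent copies, keeping both labels. We write $n\mathbf X$ for the sum of $n$ independent copies, and $[\lambda]\mathbf X=(\lambda X|T)$ for a dilate. Put
$$g[\mathbf Y;\mathbf X]=\mathb{H}(\mathbf X+\mathbf Y)-\mathbb H(\mathbf X),\qquad\sigma(\mathbf X)=g[\mathbf X;\mathbf X],$$
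$$d[\mathbf X;\mathbf Y]=\mathbb H(\mathbf X-\mathbf Y)-\tfrac12\mathbb H(\mathbf X)-\tfrac12\mathbb H(\mathbf Y).$$
Both $g$ and $d$ are averages of non-negative quantities over independent pairs of fibres. The Ruzsa distance $d$ obeys the triangle inequality. Since $\sigma(\mathbf X)=d[\mathbf X;-\mathbf X]$, this gives $d[\mathbf X;\mathbf X]\le2\sigma(\mathbf X)$.

Conditionally on the labels, $g[\mathbf Y;\mathbf X]=\mathbb I(Y;X+Y)$. Data processing therefore gives
$$g[\mathbf Y;\mathbf X+\mathbf Z]\le g[\mathbf Y;\mathbf X],\qquad g[[\lambda]\mathbf Y;[\lambda]\mathbf X]\le g[\mathbf Y;\mathbf X].\tag{2.1}$$
For possibly dependent $A,B$ we also have
$$g[(A+B|T);\mathbf X+\mathbf Z]\le g[(A|T);\mathbf X]+g[(B|T);\mathbf Z],\tag{2.2}$$
since the left side is at most $\mathbb I(A,B;A+X,B+Z)$, conditioned on the labels.

**Lemma 2.1 (Stable ensembles).** *Let $\mathcal C$ be a class of ensembles, and let $\mathbf X_0\in\mathcal C$ have $\sigma(\mathbf X_0)\le k$. Let $0<\varepsilon\le1$ and $0<\zeta\le k$. Then some $\mathbf X\in\mathcal C$ satisfies $\sigma(\mathbf X)\le4k$, $d[\mathbf X;\mathbf X_0]\le4k/\varepsilon$, and*
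$$\sigma(\mathbf Y)\ge\sigma(\mathbf X)-\tfrac\varepsilon2|\mathbb H(\mathbf Y)-\mathbb H(\mathbf X)|-\zeta\tag{2.3}$$
*whenever $\mathbf Y\in\mathcal C$ refines $\mathbf X$ or has the form $\mathbf X+\mathbf V$.*

*Proof.* Choose $\mathbf X\in\mathcal C$ minimising $\sigma(\mathbf X)+\varepsilon d[\mathbf X;\mathbf X_0]$ to within $\zeta$. The value at $\mathbf X_0$ is at most $3k$, which gives the first two claims.

If $\mathbf Y$ refines $\mathbf X$, then $\mathbb H(\mathbf Y-\mathbf X_0)\le\mathbb H(\mathbf X-\mathbf X_0)$. If $\mathbf Y=\mathbf X+\mathbf V$, then (2.1) gives $\mathbb H(\mathbf Y-\mathbf X_0)-\mathbb H(\mathbf X-\mathbf X_0)\le\mathbb H(\mathbf Y)-\mathbb H(\mathbf X)$. In both cases
$$d[\mathbf Y;\mathbf X_0]\le d[\mathbf X;\mathbf X_0]+\tfrac12|\mathbb H(\mathbf Y)-\mathbb H(\mathbf X)|,$$
and (2.3) follows. ∎

### 2.2. Iterated intersections

The next result takes the place of Croot–Sisask almost-periodicity [3]. Its proof uses entropic analogues of the sets $A\cap(A+s_1)\cap\dots\cap(A+s_n)$, familiar from work of Katz–Koester, Schoen and Sanders (see [17]).

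**Proposition 2.2 (Almost periods).** *Let $\sigma(X_0)\le k$ with $k>0$, let $0<\varepsilon\le1$, and let $J\ge1$ be an integer. Then there are ensembles $\mathbf X,\mathbf Y$ with*
$$d[\mathbf X;X_0]\ll k/\varepsilon,\qquad d[\mathbf Y;X_0]\ll e^{\varepsilon J}k/\varepsilon,\qquad g[-\mathbf Y;\mathbf X]\ll2^{-J}e^{\varepsilon J}k/\varepsilon.$$

*Proof.* For independent ensembles write $\mathbf A\wedge\mathbf B=(A|A-B)$, suppressing the original labels. The chain rule gives
$$\mathbb H(\mathbf A-\mathbf B)+\mathbb H(\mathbf A\wedge\mathbf B)=\mathbb H(\mathbf A)+\mathbb H(\mathbf B).\tag{2.4}$$
The ensemble $2(\mathbf A\wedge\mathbf B)$ refines $2\mathbf A\wedge2\mathbf B$. Applying (2.4) to $2\mathbf A,2\mathbf B$ and subtracting, we obtain the fibring inequality of [6]:
$$\sigma(\mathbf A-\mathbf B)+\sigma(\mathbf A\wedge\mathbf B)\le\sigma(\mathbf A)+\sigma(\mathbf B).\tag{2.5}$$

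Apply Lemma 2.1 to the class of all ensembles, with $\zeta=2^{-J}k$. From independent copies of the resulting $\mathbf X$, form
$$\mathbf Y_n=(X_1|X_1-X_2,\dots,X_1-X_n),\qquad D(n)=\mathbb H(\mathbf X)-\mathbb H(\mathbf Y_n).$$
Then $\mathbf Y_1=\mathbf X$ and $\mathbf Y_n\wedge\mathbf Y_{n'}=\mathbf Y_{n+n'}$. By (2.4),
$$D(n+1)-D(n)=g[-\mathbf Y_n;\mathbf X],\qquad D(2n)-D(n)=d[\mathbf Y_n;\mathbf Y_n]\le2\sigma(\mathbf Y_n).$$
By (2.5) and (2.3),
$$\sigma(\mathbf Y_{n+1})-\sigma(\mathbf Y_n)\le\sigma(\mathbf X)-\sigma(\mathbf X-\mathbf Y_n)\le\tfrac\varepsilon2(D(n+1)-D(n))+\zeta .$$
Summing, $\sigma(\mathbf Y_n)\le5k+\frac\varepsilon2D(n)$ for $n\le2^J$. Hence $D(2n)\le(1+\varepsilon)D(n)+10k$, and so $D(2^J)\le10e^{\varepsilon J}k/\varepsilon$.

Take $\mathbf Y=\mathbf Y_n$, where $n<2^J$ minimises $D(n+1)-D(n)$. This gives the bound on $g$. As $\mathbf Y$ refines $\mathbf X$, we also have $d[\mathbf Y;X_0]\le d[\mathbf X;X_0]+D(n)/2$. ∎

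### 2.3. Iterated sums

For the rest of this section the ambient group is annihilated by $m\ge2$, and $b=\lceil\log_2m\rceil$. Call $\mathbf X$ *invariant* if $[u]\mathbf X=\mathbf X$ for every unit $u$ modulo $m$.

Given independent copies $X_1,\dots,X_n,X_1',\dots,X_n'$ of $\mathbf X$, let $T$ denote all their labels, and put
$$I_n(\mathbf X)=\mathbb I\Big(\sum_jX_j\,;\,(X_j+X_j')_{j\le n}\ \Big|\ \sum_j(X_j+X_j'),\,T\Big).$$
The following lemma is Raghavan's argument, except that we retain the mutual information term.

**Lemma 2.3 (Growth).** *Let $\sigma(\mathbf X_0)\le k$ with $k>0$, let $J\ge1$ be an integer, and let $0<\varepsilon\le1/J$. Then there is $\mathbf X$ with $d[\mathbf X;\mathbf X_0]\le4k/\varepsilon$ such that*
$$\sigma(n\mathbf X)\le10k,\qquad I_n(\mathbf X)\le12\varepsilon Jk\qquad(1\le n\le2^J).$$
*If $\mathbf X_0$ is invariant, $\mathbf X$ can be chosen invariant.*

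*Proof.* Apply Lemma 2.1 with $\zeta=2^{-J}\varepsilon k$, to the class of all ensembles or of all invariant ones. Condition on $T$ throughout. Write $h(n)=\mathbb H(n\mathbf X)$, $R_j=X_1+\dots+X_j$, $R_j'=X'_1+\dots+X'_j$ and $C_j=X_j+X_j'$.

The refinement $\mathbf X_{(j)}=(X_j|R_j)$ has entropy $h(1)+h(j-1)-h(j)$. Both $\mathbf X_{(j)}$ and $n\mathbf X$ lie in our class, since their constructions commute with automorphisms. Use the chain rule, revealing $C_n,C_{n-1},\dots$ in turn, and condition the $j$-th term further on all $X_i,X_i'$ with $i>j$. This gives
$$nh(2)-h(2n)-I_n=\mathbb H(C_1,\dots,C_n|R_n,R_n')\ge\sum_{j=2}^n\mathbb H(2\mathbf X_{(j)}).$$
Subtract $\sum_{j=2}^n\mathbb H(\mathbf X_{(j)})=nh(1)-h(n)$ and apply (2.3). With $D=h(2^J)-h(1)$, we get
$$\sigma(n\mathbf X)+I_n\le n\sigma(\mathbf X)-\sum_{j=2}^n\sigma(\mathbf X_{(j)})\le\sigma(\mathbf X)+\tfrac\varepsilon2D+\varepsilon k .$$
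Since $D=\sum_{i<J}\sigma(2^i\mathbf X)$, it follows that $D\le5Jk+D/2$. Thus $D\le10Jk$ and $\sigma(n\mathbf X)\le10k$. Finally, (2.3) gives $\sigma(n\mathbf X)\ge\sigma(\mathbf X)-\frac\varepsilon2D-\varepsilon k$, so $I_n\le\varepsilon D+2\varepsilon k$. ∎

### 2.4. Groups of bounded torsion

We first show that invariance costs only a constant factor in $\sigma$. The use of binary expansions for dilates goes back to Bukh [1].

**Lemma 2.4 (Symmetrisation).** *If $\sigma(X_0)\le k$ with $k>0$, there is an invariant $\mathbf X_1$ with $\sigma(\mathbf X_1)\ll k$ and $d[\mathbf X_1;X_0]\ll kb$.*

*Proof.* Take $\mathbf X$ from Lemma 2.3 with $J=2b$ and $\varepsilon=1/J$. Put
$$\mathbf Y=\sum_{\lambda=1}^{m-1}[\lambda]\mathbf X,\qquad\mathbf Z=2^J\mathbf X,\qquad\mathbf Z^*=\sum_{t=0}^{b-1}[2^t]\mathbf Z .$$
Then $\mathbf Y$ is invariant, $\sigma(\mathbf Z)\le10k$, and $\mathbb H(\mathbf Z)\le\mathbb H(\mathbf X)+10Jk$. By (2.2),
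$$g[[2]\mathbf Z;\mathbf Z]\le\sigma(\mathbf Z)+g[[2]\mathbf Z;2\mathbf Z]\le30k.$$
Adding the summands of $\mathbf Z^*$ one at a time and using (2.1), we find $\mathbb H(\mathbf Z^*)\le\mathbb H(\mathbf Z)+30kb$.

Expand each $\lambda$ in binary. This expresses $2^b\mathbf Y$ as $\sum_{t<b}[2^t]V_t$, where each of the dependent variables $V_t$ is a sum of at most $2^J$ independent copies of $\mathbf X$. By (2.2) and (2.1), $g[2^b\mathbf Y;\mathbf Z^*]\le b\,\sigma(\mathbf Z)$. Therefore
$$\mathbb H(\mathbf X)\le\mathbb H(\mathbf Y)\le\mathbb H(2^b\mathbf Y+\mathbf X)\le\mathbb H(\mathbf X)+O(kb).$$
So $\sigma(2^i\mathbf Y)\ll k$ for some $i<b$, and also $d[2^i\mathbf Y;-\mathbf X]\ll kb$. Take $\mathbf X_1=2^i\mathbf Y$ and use the triangle inequality. ∎

We need the entropic Balog–Szemerédi–Gowers lemma [6, Lemma A.2]. It states that any jointly distributed $A,B$ satisfy
$$\sum_z\mathbb P(A+B=z)\,\sigma(A|A+B=z)\le3\mathbb I(A;B)+2\mathbb H(A+B)-\mathbb H(A)-\mathbb H(B).\tag{2.6}$$
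In [6] the left side involves the distance between the fibres of $A$ and $B$. This is the same quantity, since $B=z-A$ on the fibre.

**Proposition 2.5 (Halving).** *If $\sigma(X_0)\le k$ with $k>0$, there is a random variable $X'$ with $\sigma(X')\le k/2$ and $d[X';X_0]\ll kb$.*

*Proof.* Let $r$ be a large absolute constant and $L=2^r$. Apply Lemma 2.4, and then Lemma 2.3 with $J=b+2$ and $\varepsilon=c/J$, where $c$ is small in terms of $r$. We obtain an invariant $\mathbf X$ with $d[\mathbf X;X_0]\ll kb/c$ and
$$\sigma(n\mathbf X)\ll k\quad(n\le4m),\qquad \delta:=I_m(\mathbf X)\le\frac k{20L}.$$
The implied constants below do not depend on $r$ or $c$. Write $h(n)=\mathbb H(n\mathbf X)$.

*Step 1: shifted columns.* Take independent copies $X_j,X_j'$ of $\mathbf X$, indexed by $j\in\mathbb Z/m\mathbb Z$ and with labels $T$. Put
$$R=\sum_jX_j,\qquad W=\Big(\sum_j(X_j+X_j'),\,T\Big),\qquad Z_t=\sum_jj(X_{j-t}+X_j').$$
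Weighted sums of this kind were introduced in [7]. By torsion, $Z_{t+1}=Z_t+R$. Relabelling the $X_j$ shows that $\mathbb I(R;Z_t|W)\le\delta$ for every $t$. Also $\mathbb H(R|W)=h(m)-\sigma(m\mathbf X)$.

By the Chinese remainder theorem, every residue modulo $m$ is a sum of two or three units. By invariance, $(Z_t|T)$ is therefore a sum of three dependent terms, each a copy of $n\mathbf X$ for some $0\le n\le2m$. So (2.2) gives
$$\mathbb H\big((Z_t|T)+6m\mathbf X\big)\le h(6m)+3\sigma(2m\mathbf X)\le h(m)+O(k).\tag{2.7}$$

*Step 2: a Markov chain.* Conditionally on $W$, let $Y_0$ have the law of $Z_0$. Given the past, sample $R_{t+1}$ from the law of $R$ conditioned on $W$ and on $Z_t=Y_t$, and put $Y_{t+1}=Y_t+R_{t+1}$. By induction, $(Y_t,R_{t+1},W)$ has the law of $(Z_t,R,W)$. Hence
$$\mathbb H(Y_0,R_1,\dots,R_L|W)\ge\mathbb H(Y_0|W)+\sum_{t=1}^L\mathbb H(R_t|W)-L\delta .$$
So any two disjoint subfamilies of $Y_0,R_1,\dots,R_L$ have mutual information at most $L\delta\le k/20$ given $W$.

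For a block sum $V=R_{s+1}+\dots+R_t=Y_t-Y_s$, this implies
$$\mathbb H(R|W)-L\delta\le\mathbb H(V|W)\le\mathbb H(V|Y_s,W)+L\delta\le\mathbb H(Z_t|W)+L\delta.$$
By (2.7), every block sum has $\mathbb H(V|W)=h(m)+O(k)$.

*Step 3: choosing a fibre.* We pigeonhole over scales, as in the asymmetric Balog–Szemerédi–Gowers theorem [18]. For $0\le i\le r$, average $\mathbb H(V|W)$ over the dyadic blocks of length $2^i$. One of the $r$ increments of these averages is at most $O(k/r)$. Thus the sums $A,B$ over the two halves of some dyadic block satisfy
$$2\mathbb H(A+B|W)-\mathbb H(A|W)-\mathbb H(B|W)\le O(k/r).$$
Let $\mathbf U=(A|A+B,W)$. By (2.6), the mean of $\sigma$ over the fibres of $\mathbf U$ is at most $3k/20+O(k/r)$. This is at most $k/5$ if $r$ is large.

It remains to bound the distance. We have
$$\mathbb H(\mathbf U)=\mathbb H(A,B|W)-\mathbb H(A+B|W)\ge h(m)-O(k).$$
Writing $A=Y_t-Y_s$ and using (2.2) and (2.7), we also have
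$$\mathbb H(\mathbf U-\mathbf X)\le\mathbb H(\mathbf X-\mathbf X)+g[(Y_t|W);\mathbf X]+g[(Y_s|W);\mathbf X]\le h(1)+O(kb).$$
Hence $d[\mathbf U;\mathbf X]\ll kb$. By Markov's inequality, some fibre $X'$ of $\mathbf U$ has $\sigma(X')\le k/2$ and $d[X';\mathbf X]\ll kb$. The triangle inequality completes the proof. ∎

*Proof of Theorem 1.5.* We may assume that $A$ generates the group, which is then finite. The uniform variable $U_A$ has $\sigma(U_A)\le\log K$. Iterate Proposition 2.5 and pass to a convergent subsequence of laws. The distances form a geometric series, so the limit $X$ has $\sigma(X)=0$ and $d[U_A;X]\le M$, where $M\ll\log m\log K$.

Since $\sigma(X)=0$, the law of $X$ is invariant under all differences of its support. It is thus uniform on a coset of a subgroup $H$. The most likely value of $U_A-X$ has probability at least $e^{-M}(|A||H|)^{-1/2}$. So some $A'=A\cap(z+H)$ has $|A'|\ge e^{-M}(|A||H|)^{1/2}$. As $|A'|\le\min(|A|,|H|)$, this implies $|A'|\ge e^{-2M}\max(|A|,|H|)$.

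The set $A$ meets at most $|A+A'|/|A'|\le Ke^{2M}$ cosets of $H$. If $|H|>|A|$, replace $H$ by a subgroup whose size lies in $(|A|/m,|A|]$. This costs a further factor of at most $me^{2M}$. ∎

## 3. From almost periods to coset progressions

We now prove Theorem 1.4. The passage through large spectra follows Green and Ruzsa [8] and Sanders [17], and the use of Pinsker's inequality follows Raghavan [14]. We first record two standard facts.

**Lemma 3.1.** *Let $\Lambda$ be a lattice of full rank in $\mathbb R^N$, and let $\Omega$ be the unit ball of a norm.*

1. *If $\Lambda\cap\Omega$ spans $\mathbb R^N$, then $|\Lambda\cap\Omega|\le(N+1)^N\operatorname{vol}\Omega/\det\Lambda$.*
2. *Some basis $w_1,\dots,w_N$ of $\Lambda$ has $\prod_i\|w_i\|_\Omega\le(2N)^N\det\Lambda/\operatorname{vol}\Omega$.*

*Proof.* In (1), $N\Omega$ contains a fundamental domain, whose translates by $\Lambda\cap\Omega$ are disjoint subsets of $(N+1)\Omega$. For (2), combine Minkowski's second theorem with Mahler's basis, in which $\|w_i\|_\Omega$ is at most $i$ times the $i$-th successive minimum (see [18, §3.5]). ∎

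Increasing $K$ if necessary, we may assume that $k=\log K$ exceeds a large constant. We may also assume that $\varepsilon\ge1/\log k$, since the case $\varepsilon=1/\log k$ implies the smaller ones. Then $k\le M\le k^2$.

Let $U$ be uniform on $A$. Apply Proposition 2.2 with $\varepsilon/50$ in place of $\varepsilon$ and $J=\lceil24\log_2k\rceil$, and select fibres by Markov's inequality. We get independent random variables $X,Y$ with
$$d[U;X]\ll k/\varepsilon,\qquad d[U;Y]\ll M,\qquad\mathbb H(X-Y)-\mathbb H(X)\le k^{-21}.$$
Let $B(r)$ be the set of $y$ for which $X+y$ and $X$ are within total variation distance $r$. These sets are symmetric, are finite for $r<1$, and satisfy $B(r)+B(r')\subset B(r+r')$.

*Step 1: comparison with $A$.* Let $V$ be independent of $U$ with law $p$, and let $q$ be the law of $U-V$. Put
$$i_1=\log\frac{p(V)}{q(U-V)},\qquad i_2=\log\frac1{|A|q(U-V)}.$$
Then $\mathbb E(i_1+i_2)=2d[U;V]$, and $\mathbb Ee^{-i_j}\le1$ for $j=1,2$. Since $|t|\le t+2e^{-t}$, Markov's inequality gives
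$$\mathbb P\big(|i_1|+|i_2|\le8d[U;V]+16\big)\ge3/4.\tag{3.1}$$

Taking $V=X$, we find a set $E$ with $|E|\le e^{O(k/\varepsilon)}|A|$ and $\mathbb P(U-X\in E)\ge3/4$. Let $Z$ be independent of $U,X$, with any law $\nu$ on $B(1/2)$. Then $\mathbb P(U-X-Z\in E)\ge1/4$, so $U-Z$ lies in some translate of $E$ with probability at least $1/4$.

Two independent copies of $U-Z$ therefore agree with probability at least $1/(16|E|)$. This probability is also at most $\max_z\nu(A-z)/|A|$. Hence
$$\max_z\nu(A-z)\ge e^{-O(k/\varepsilon)}.\tag{3.2}$$
It now suffices to find $P$ inside $B(1/2)$. Taking $\nu$ uniform in (3.2) shows that $|B(1/2)|\le e^{O(M)}|A|$.

The mean over $y\sim Y$ of the relative entropy of $X-y$ with respect to $X-Y$ equals $\mathbb H(X-Y)-\mathbb H(X)$. By the inequalities of Markov and Pinsker, there is a set $E'$ with $\mathbb P(Y\in E')\ge3/4$ and $E'-E'\subset B(k^{-10})$. Now take $V=Y$ in (3.1). As $i_1-i_2=\log(|A|p(Y))$, we get $|E'|\ge e^{-O(M)}|A|$. So for some integer $M_1\ll M$,
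$$|B(k^{-10})|\ge e^{-M_1}\max(|A|,|B(1/2)|).$$

*Step 2: a Bohr set.* Put $l=M_1+2$ and $\delta=k^{-5}$. There are $\gg k^8$ positive multiples $r$ of $k^{-10}$ below $1/(4l)$. One of them satisfies $|B(r+k^{-10})|\le(1+\delta)|B(r)|$.

Let $\mu$ be uniform on $B(r)$, and let $\Gamma$ be the set of characters with $|\hat\mu(\gamma)|\ge1/2$. Write
$$\mathcal N(\rho)=\{x:\|\gamma\cdot x\|_{\mathbb R/\mathbb Z}\le\rho\text{ for all }\gamma\in\Gamma\}.$$
Translation by $x\in B(k^{-10})$ moves $\mu$ by at most $2\delta$ in $\ell^1$. Thus $|e(\gamma\cdot x)-1|\le4\delta$ on $\Gamma$, and $B(k^{-10})\subset\mathcal N(\delta)$.

Conversely, let $x\in\mathcal N(1/6)$. Fourier inversion and Plancherel's theorem give
$$\mu^{*2l}(x)\ge\frac12\int\hat\mu^{2l}-\frac32\int_{\Gamma^c}\hat\mu^{2l}\ge\frac1{2|B(1/2)|}-\frac{3\cdot4^{1-l}}{2|B(r)|}>0 .$$
So $\mathcal N(1/6)\subset B(2lr)\subset B(1/2)$.

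*Step 3: the rank.* For $x\in\mathcal N(1/6)$, let $\theta(x)\in\ell^\infty(\Gamma)$ be the lift of $(\gamma\cdot x)_\gamma$ with norm at most $1/6$. The fibres of $\theta$ are cosets of the finite group $H=\mathcal N(0)$.

Let $\Lambda$ be the group generated by $\theta(\mathcal N(\delta))$, and let $\Lambda(\rho)$ be the set of its elements of norm at most $\rho$. Every element of $\Lambda$ is a lift of some $(\gamma\cdot x)_\gamma$. Hence $\Lambda(\delta)=\theta(\mathcal N(\delta))$ and $\Lambda(1/6)\subset\theta(\mathcal N(1/6))$. It follows that
$$|\Lambda(1/6)|\le e^{M_1}|\Lambda(\delta)|.$$
In particular $\Lambda$ is a lattice in its real span, of rank $d$ say.

Choose a prime $q\in[k,2k]$ and put $s=\min(d,\lfloor k^3\rfloor)$. Since $\Lambda(\delta)$ generates $\Lambda$, it contains $v_1,\dots,v_s$ that are independent modulo $q\Lambda$. The points
$$c_1v_1+\dots+c_sv_s+qv\qquad(0\le c_i<q,\ v\in\Lambda(\delta))$$
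are distinct, and have norm at most $(s+1)q\delta\le1/6$. So $q^s\le e^{M_1}$. This forces $s=d$, and $d\ll M/\log k\ll M/\log2M$.

*Step 4: the progression.* Apply Lemma 3.1 with $\Omega$ the ball of radius $\delta$, and put $T_i=\lfloor1/\|w_i\|_\Omega\rfloor$. Discard the indices with $T_i=0$. For the others, $w_i=\theta(x_i)$ for some $x_i\in\mathcal N(\delta)$.

The set $P=H+\{\sum n_ix_i:|n_i|\le T_i\}$ lies in $\mathcal N(d\delta)\subset B(1/2)$, and applying $\theta$ shows that it is proper. Finally,
$$|P|\ge|H|\prod_{i=1}^d\|w_i\|_\Omega^{-1}\ge(2d(d+1))^{-d}|\mathcal N(\delta)|\ge e^{-O(M)}|A|.$$
Together with (3.2), this proves Theorem 1.4. ∎

## 4. Constructing the quadratic phase

For a tuple $S=(\xi_1,\dots,\xi_N)$ of characters of $G$, Jamneshan and Tao introduced the lifted group
$$G_S=\{(x,\theta)\in G\times\mathbb R^N:\theta_i\equiv\xi_i\cdot x\pmod 1\text{ for all }i\}.$$
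A subset of $G\times\hat G$ is a *graph* if it projects injectively to $G$. Given a parameter $M\ge2$, we write $X\lesssim Y$ for $X\le e^{O(M)}Y$.

**Proposition 4.1.** *Let $f\colon G\to\mathbb C$ be $1$-bounded, let $e^{-M}\le\kappa\le1$, and let $A\subset G\times\hat G$ be a graph on which $|a_f|\ge\kappa$. Let $P$ be a proper coset progression of rank $d\ll M/\log M$ with $|P|\gtrsim|G|$. Suppose that every probability measure on $P$ gives mass at least $\kappa$ to some translate of $A$.*

*Then there are a subgroup $G'\le G$ of index $\lesssim1$, a tuple $S$ of at most $2d$ characters of $G'$, a quadratic $\phi\colon G'_S\to\mathbb R/\mathbb Z$, and a finite set $R\subset G'_S$, such that:*

1. *$|R|\gtrsim|G|$, and the $\theta$-coordinates of $R+R$ lie in $\lesssim1$ unit cubes.*
2. *$R$ contains every $(h,\theta)\in G'_S$ with $\|\theta\|_\infty<\rho_1$, for some $\rho_1\gtrsim1$.*
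3. *For every probability measure $\nu$ on $R+R$,*
$$\mathbb E_{x\in G}\sup_\chi\big|\mathbb E_{v=(h,\theta)\sim\nu}f(x+h)e(-\phi(v)-\chi(v))\big|\ge\kappa^4/6,$$
*where $\chi$ ranges over the characters of $G'_S$.*

The proof adapts the symmetry argument of [9] and the midpoint construction of [11]. Those papers shrink Bohr sets by a power of the correlation, which would cost $\kappa^{-O(d)}$ here. We shrink only by powers of $M$.

*Proof.* Parametrise $P$ by the box $Q=\{u\in L:|n_i(u)|\le T_i\}$, where $L=H\oplus\mathbb Z^d$ has integer coordinates $n_i$ and basis vectors $e_i$. Let $(\pi,\mu)\colon L\to G\times\hat G$ be the homomorphism taking $Q$ to $P$. Put
$$B(u,v)=\mu(u)\cdot\pi(v),\qquad\omega(u,v)=B(u,v)-B(v,u).$$
As $A$ is a graph, $\pi$ is injective on a subset of $Q$ of density at least $\kappa$. Hence $|Q|\lesssim|G|$. The translates of this subset by $Q\cap\ker\pi$ are disjoint, so
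$$|Q\cap\ker\pi|\le2^d/\kappa\lesssim1.\tag{4.1}$$

Let $\nu_1,\nu_2$ be probability measures on $Q$. For some $(h_0,\xi_0)$ we have $\mathbb E_{u\sim\nu_1}|a_f(h_0+\pi u,\xi_0+\mu u)|\ge\kappa^2$. Expand $a_f$, and replace $x$ by $x-h_0+\pi v$. This gives
$$\mathbb E_{x}\big|\mathbb E_{u\sim\nu_1,v\sim\nu_2}b(x,u)b'(x,v)f(x+\pi(u+v))e(-B(u,v))\big|\ge\kappa^2.\tag{4.2}$$
Here and below $b,b'$ are $1$-bounded functions that may change from line to line.

*Step 1: symmetry.* Take both measures uniform, and fix a suitable $x$. Cauchy–Schwarz in $w=u+v$ gives
$$\sum_w\Big|\sum_ub(u)b'(w-u)e(-B(u,w-u))\Big|^2\gtrsim|Q|^3,$$
with $b,b'$ supported on $Q$. Expand the square with variables $u,u'$, and write $w=u+u'+z$, so that $z\in Q+Q$. The phase becomes $-\omega(u,u')-B(u,z)+B(u',z)$. Fixing $z$, we get $|\mathbb E_{u,u'\in Q}b(u)b'(u')e(-\omega(u,u'))|\gtrsim1$. Two more applications of Cauchy–Schwarz yield
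$$\sum_{u\in Q+Q}\big|\mathbb E_{v\in Q}e(\omega(u,v))\big|^2\gtrsim|G|.\tag{4.3}$$

Let $\tilde L$ be the group of pairs $(u,t)\in L\times\mathbb R^d$ with $\omega(u,H)=0$ and $t_i\equiv\omega(u,e_i)\pmod1$. We pull back $\pi,n_i,B,\omega$ to $\tilde L$. Define
$$y=(n_i/T_i,\ 10dT_it_i)_{i\le d}\colon\tilde L\to\mathbb R^{2d},\qquad R(s)=\{\|y\|_\infty\le s\}.$$
The set $R(1)$ projects injectively into $Q$.

The summand in (4.3) vanishes unless $\omega(u,H)=0$, and is at most $\prod_i\min(1,(T_i\|\omega(u,e_i)\|_{\mathbb R/\mathbb Z})^{-2})$. For $0<s\le1$, divide the range of $n_i$ into $\lceil4/s\rceil$ equal intervals, and the range of $\omega(u,e_i)$ into $\lceil10dT_i/s\rceil$ equal arcs. Taking differences, we see that each resulting cell contains at most $|R(s)|$ contributing points $u$. The suprema of our upper bound over the cells sum to $O(d/s^2)^d$. Hence
$$|R(s)|\gtrsim s^{2d}|G|\qquad(0<s\le1).\tag{4.4}$$

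*Step 2: integration.* Let $L'$ be the subgroup of $\tilde L$ generated by $R(1)$. The real bilinear form $\beta(u,v)=\sum_it_i(u)n_i(v)$ is congruent to $\omega$ modulo $1$, and $|\beta|\le1/10$ on $R(1)^2$. Therefore the integer $\beta(u,v)+\beta(v,u)$ vanishes on $R(1)^2$, and hence on $L'\times L'$. It follows that $B-\beta/2$ is a symmetric $\mathbb R/\mathbb Z$-valued form on $L'$.

By [11, Lemma 2.4(i)], every symmetric bilinear $\mathbb R/\mathbb Z$-valued form on a finitely generated abelian group equals $\phi(u+v)-\phi(u)-\phi(v)$ for some quadratic $\phi$. We choose $\phi$ on $L'$ with
$$\phi(u+v)=\phi(u)+\phi(v)+B(u,v)-\beta(u,v)/2.\tag{4.5}$$
Let $F_0=L'\cap\ker\pi\cap\ker y$. For $z\in F_0$, (4.5) reads $\phi(u+z)=\phi(u)+\phi(z)$. After subtracting a character of $L'$ that extends $\phi|_{F_0}$, we may assume that $\phi$ is $F_0$-invariant.

*Step 3: local correlation.* Let $1/s_0$ be the integer part of a large constant multiple of $M^2$. By (4.4), $|R(s_0/2)|\gtrsim|G|$. By the pigeonhole principle, some $D=R(js_0)$ with $1\le j<1/s_0$ satisfies $|D+R(s_0)|\le2|D|$.

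Apply (4.2) with $\nu_1$ uniform on $D$ and $\nu_2=\nu$ any probability measure on $R(s_0)$. Eliminate $B$ using (4.5). On $R(1)^2$, the Taylor series expresses $e(-\beta(u,v)/2)$ as a combination of products $b(u)b'(v)$, with coefficients of total size less than $2$. Writing $f_x(u)=f(x+\pi u)e(-\phi(u))$, we obtain
$$\mathbb E_x|\mathbb E_{u\in D,v\sim\nu}b(x,u)b'(x,v)f_x(u+v)|\ge\kappa^2/2 .$$
By Cauchy–Schwarz,
$$\mathbb E_x\mathbb E_{u,u'\in D}\big|\mathbb E_{v\sim\nu}f_x(u+v)\overline{f_x(u'+v)}\big|\ge\kappa^4/4.$$
Put $\Phi(x)=\sup_\chi|\mathbb E_{v\sim\nu}f_x(v)e(-\chi(v))|$. By (4.5), the Fourier transform of $v\mapsto\nu(v)f_x(u+v)$ is bounded by $\Phi(x+\pi u)$. Since $u'+v\in D+R(s_0)$, Plancherel's theorem bounds the average over $u'$ by $\sqrt2\,\Phi(x+\pi u)$. Thus
$$\mathbb E_x\Phi(x)\ge\kappa^4/6.\tag{4.6}$$

*Step 4: coordinates.* Let $V$ be the real span of the lattice $y(L')$, let $N=\dim V\le2d$, and put $\Omega=V\cap[-1,1]^{2d}$. The lattice $y(L'\cap\ker\pi)$ has full rank in $V$. Identify it with $\mathbb Z^N$ using the basis of Lemma 3.1(2), and write $\theta\colon L'\to\mathbb R^N$ for $y$ in these coordinates.

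Modulo $\mathbb Z^N$, the map $\theta$ factors through $G'=\pi(L')$, and so defines a tuple $S$ of characters of $G'$. The map $(\pi,\theta)\colon L'\to G'_S$ is surjective with kernel $F_0$. By (4.1),
$$|F_0|\,|\mathbb Z^N\cap\Omega|\lesssim1.\tag{4.7}$$

Let $R$ be the image of $R(s_0/2)$, so that $|R|\gtrsim|G|$. A measure on $R+R$ lifts to an $F_0$-invariant measure on $R(s_0)$. For such a measure, only characters vanishing on $F_0$ contribute to $\Phi$. So (4.6) gives (3).

Put $a_i=1/(N\|w_i\|_\Omega)$. The box $\Pi=\prod[-a_i,a_i]$ lies in $\Omega$ and has volume at least $N^{-2N}\operatorname{vol}\Omega$. By a packing argument, $\lesssim1$ translates of $\Pi$ cover $\Omega$. By (4.7), $\prod\max(1,a_i)\lesssim1$. So $\lesssim1$ unit cubes cover $\Omega$, proving (1). Exactly $|G'|$ elements of $G'_S$ lie over each half-open unit cube, so also $|G'|\gtrsim|G|$.

Finally, each point of the lattice $\theta(L')$ lies under $|G'|\det\theta(L')$ elements of $G'_S$. Lemma 3.1(1) therefore gives $|R(1)|/|F_0|\le|G'|(N+1)^N\operatorname{vol}\Omega$. Hence $\prod a_i\gtrsim\operatorname{vol}\Omega\gtrsim1$. Since $\prod\max(1,a_i)\lesssim1$, every $a_i$ is $\gtrsim1$, and (2) follows. ∎

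## 5. Proofs of the inverse theorems

We start from Gowers' argument [5], in the form [9, Proposition 5.4], which holds in every finite abelian group. If $f$ is $1$-bounded and $\|f\|_{U^3(G)}\ge\eta$ with $\eta\le1/2$, it provides a graph $A\subset G\times\hat G$ with
$$|A|\ge\eta^{O(1)}|G|,\qquad|A+A|\le\eta^{-O(1)}|A|,\qquad|a_f|\ge\eta^{O(1)}\text{ on }A.$$
Put $k=\log(1/\eta)$. We can apply Proposition 4.1 in two ways.

* **(a)** By Theorem 1.4, with $M\asymp k^{1+\varepsilon}/\varepsilon$ and $\kappa=\eta^{O(1/\varepsilon)}$.
* **(b)** By Theorem 1.5, with $P=H$, $d=0$, $M\asymp k\log2m$ and $\kappa=e^{-M}$. The hypothesis on measures follows by averaging over translates by $H$.

In either case, choose $r'\le\log_2[G:G']\ll M$ characters of $G$ whose common kernel is $G'$. If $G$ is generated by $r$ elements, we may take $r'\le r$. Extend the members of $S$ to $G$ and append these $r'$ characters, obtaining a tuple $\tilde S$.

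### 5.1. Bohr sets

*Proof of Theorem 1.1.* Use (a). For $\rho\le\min(\rho_1,1/100,1/[G:G'])$, projection identifies $\{(h,\theta)\in G'_S:\|\theta\|_\infty<\rho\}$ with $\mathrm{Bohr}(\tilde S,\rho)$. It preserves additive quadruples in both directions, so $\phi$ becomes a locally quadratic function on the Bohr set.

Apply Proposition 4.1(3) to the uniform measure on this set. By restricting to $\mathbb Z^{|S|}$, one sees that every character of $G'_S$ has the form $\xi\cdot h+\alpha\cdot\theta$, with $\xi\in\hat G$ and $\alpha\in[0,1)^{|S|}$. Deleting $\alpha\cdot\theta$ changes the average by $O(|S|\rho)$. This is at most $\kappa^4/12$ once $\rho\le\rho_0$, for a suitable $\rho_0\gtrsim1$. The theorem follows with $\tilde S$ in place of $S$. ∎

### 5.2. Nilmanifolds

*Proof of Theorem 1.2.* If $m\le k$, use (b). Otherwise use (a) with $\varepsilon=1/\ell$. In both cases $M\ll k\ell$ and $d\ll k$, so $N=|\tilde S|$ obeys the stated bounds.

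In any dimension, put $w(\theta)=\prod_i\max(0,1-4|\theta_i|)$. Its translates by vectors with entries in $\frac14\mathbb Z$ sum to $1$. Apply Proposition 4.1(3) to the law of $u+v$, with $u,v$ independent and uniform in $R$. Fix suitable $x_0$ and $\chi$, and insert this partition of unity. By Proposition 4.1(1), there is $\theta_0$ for which
$$\Psi(h,\theta)=f(x_0+h)\,w(\theta-\theta_0)\,e(-(\phi+\chi)(h,\theta))$$
satisfies $|\sum_{u,v\in R}\Psi(u+v)|\gtrsim|R|^2$. By Plancherel's theorem, $\|\hat\Psi\|_\infty\gtrsim|R|$. After absorbing characters into $\phi$, we have
$$\Big|\sum_{(h,\theta)\in G'_S}f(x_0+h)w(\theta-\theta_0)e(-\phi(h,\theta))\Big|\gtrsim|G|.\tag{5.1}$$

The group $G'_S$ is the kernel of the projection of $G_{\tilde S}$ to its last $r'$ real coordinates. The image is free abelian, so $G'_S$ is a direct summand, and $\phi$ extends to a quadratic function on $G_{\tilde S}$. The indicator of $G'_S$ is an average of linear phases. After adding another character to $\phi$ and padding $\theta_0$ with zeros, we may therefore sum over $G_{\tilde S}$ in (5.1). Translating in $G_{\tilde S}$, we may also take $x_0=0$ and $\theta_0\in[-1/2,1/2]^N$.

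Define
$$F(\theta,\psi)=\sum_{n\in\mathbb Z^N}w(\theta+n-\theta_0)e(\psi(n)).$$
This function is right-invariant under $H(\mathbb Z^N)$. The construction in [11, §3] associates to any quadratic $\phi$ on $G_{\tilde S}$ the polynomial map $g(x)=(\theta,\psi)H(\mathbb Z^N)$, where $(x,\theta)\in G_{\tilde S}$ and $\psi(n)\equiv\phi(x,\theta+n)\pmod 1$ on $\mathbb Z^N$. (That construction does not require the frequencies to be distinct.) Thus
$$F(g(x))=\sum_{\theta:(x,\theta)\in G_{\tilde S}}w(\theta-\theta_0)e(\phi(x,\theta)),$$
and (5.1) is the required correlation.

At most one term in the sum defining $F$ is non-zero, so $|F|\le1$. For that term, $z=\theta+n$ lies in $[-1,1]^N$. Under left multiplication, the derivative of $F$ along a Lie algebra element $(v,\lambda)$ is, almost everywhere,
$$\big(v\cdot\nabla w(z-\theta_0)+2\pi i\lambda(z)w(z-\theta_0)\big)e(\psi(n)).$$
If $(v,\lambda)$ is a unit vector, this is at most $4\sqrt N+2\pi(N+1)$ in modulus. We may assume $N\ge1$ by appending a trivial character, so the Lipschitz constant is $O(N)$. ∎

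### 5.3. Vector spaces

*Proof of Theorem 1.3.* Use (b). Then $S$ is empty, and (5.1) gives a correlation $\eta^{O(\log p)}$ with a quadratic phase supported on a coset of $G'$. Since $G'$ is a direct summand of $\mathbb F_p^n$, the phase extends to $G$. Expanding the indicator of the coset as an average of linear phases proves the first claim. The second is proved in Appendix A. ∎

## Appendix A. Optimality of the exponent in vector spaces

Let $p$ be a large prime and $q=\lceil\sqrt p\rceil$. Define $f_0\colon\mathbb F_p\to\mathbb C$ by $f_0(x)=e(x^2/(2pq))$ for $0\le x<p$. Summing two geometric series gives
$$|a_{f_0}(h,\xi)|\ll\sum_{h'\in\{h,h-p\}}\Big(1+\frac{\operatorname{dist}(h'-q\xi,\,pq\mathbb Z)}q\Big)^{-1}\qquad(0\le h<p).\tag{A.1}$$
So $\sum_\xi|a_{f_0}(h,\xi)|^{3/2}\ll1$, while $\sum_\xi|a_{f_0}(h,\xi)|^2=1$. Each $h$ therefore has a coefficient of size $\gg1$, and $\|f_0\|_{U^3}\ge c$ for an absolute $c\in(0,1/2]$.

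We claim that the sum of $|a_{f_0}|^2$ over any affine subspace of $\mathbb F_p^2$ of dimension $j$ is at most $(C\sqrt p)^j$. This is clear for points, vertical lines and the plane.

On a line $\xi=\lambda h+\mu$, we count the $h'\in(-p,p)$ for which $(1-\lambda q)h'-\mu q$ is within $Tq$ of $pq\mathbb Z$, where $T\ge1$.

* If $p\nmid1-\lambda q$, then $1-\lambda q$ is a unit modulo $pq$, and the count is $O(Tq)$.
* If $p\mid1-\lambda q$, then $h'$ is confined to $O(1+Tq/p)$ classes modulo $q$, each containing $O(p/q)$ values.

In both cases the count is $O(T\sqrt p)$. Summing the square of (A.1) over dyadic $T$ proves the claim.

Now let $f=f_0^{\otimes n}$, so that $\|f\|_{U^3}\ge\eta:=c^n$. For a quadratic $\phi$, the difference $\phi(x+h)-\phi(x)$ is affine in $x$, with frequency $\Xi h$ for some linear map $\Xi$. By Cauchy–Schwarz,
$$|\mathbb E_xf(x)e(-\phi(x))|^4\le p^{-n}\sum_h\prod_{i=1}^n|a_{f_0}(h_i,(\Xi h)_i)|^2 .$$
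Once the earlier pairs are fixed, $(h_i,(\Xi h)_i)$ ranges over an affine subspace of some dimension $j_i$ depending only on $i$, and $\sum j_i=n$. By the claim, the right side is at most $(C/\sqrt p)^n$. So every quadratic phase has correlation at most $\eta^{c'\log p}$ with $f$, for an absolute $c'>0$. ∎
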